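\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Critical Potts maps and inventories with feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first study a last-in-first-out inventory with two products, in which both production and demand depend on the type of the freshest item. No symmetry between the products is assumed. When the inventory has no drift, we show that it scales to a Brownian motion. In the non-degenerate phase we compute the covariance and the exponent for the probability that the inventory clears exactly.

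We then apply this to two models of random planar maps. For maps weighted by the $q$-state Potts partition function, with $0<q<4$ and any weight per vertex, we give an explicit critical temperature. At this temperature we prove the predicted string susceptibility exponent and convergence to Liouville quantum gravity in the peanosphere sense. For general $q$ these were known only for the vertex weight that makes the model self-dual. For the active spanning trees with bending energy of Gwynne, Kassel, Miller and Wilson, we determine the scaling limit for all values of the parameters $y$ and $z$. The SLE parameter satisfies $\cos(4\pi/\kappa)=(z-y)/(1+z)$, and the limit degenerates exactly when $y\ge 2z+1$.
\end{abstract}

\section{Introduction}

A rooted planar map is a connected graph drawn on the sphere, up to deformation, with a distinguished oriented edge. The Potts partition function of a map $M$ is
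\[
 P_M(q,v)=\sum_{A\subset E(M)}q^{k(A)}v^{|A|},
\]
where $k(A)$ is the number of components of the spanning subgraph $A$. For integer $q$ it counts $q$-colorings with weight $1+v$ per monochromatic edge. The Potts model coupled to two-dimensional gravity is obtained by sampling a map with $n$ edges with probability proportional to $w^{|V(M)|}P_M(q,v)$. The basic case is $w=1$.

Write $\sqrt q=2\cos\theta$ with $0<\theta<\pi/2$. It has long been predicted \cite{KPZ,Daul,EB,BBG} that there is a critical value of $v$ at which the total weight of the maps behaves like
\begin{equation}\label{e.kpz}
 t^{-n}\,n^{-1-\pi/(\pi-\theta)}
\end{equation}
for some $t>0$, and at which large maps resemble a Liouville quantum gravity (LQG) surface whose parameter depends only on $q$. Sheffield \cite{Sh} treated the self-dual point $w=q^{-1/2}$, $v=\sqrt q$. He encoded the decorated map by the history of a stack of hamburgers and cheeseburgers, so that the non-local weight $q^{k(A)}$ becomes a local preference for the freshest burger. His analysis uses the symmetry between the two burgers, which is planar duality. For other $w$ (in particular for $w=1$ when $q\neq1$) this symmetry is absent, and duality does not locate the critical point.

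We keep the encoding and give up the symmetry. In Sections \ref{s.setup} and \ref{s.proofs} we study a restaurant in which the cook and the customers both react to the top burger. We cut the past into pieces: the first goes back to the making of the top burger, the next to the making of the burger that was on top just before that, and so on. The pieces form a Markov renewal sequence, and this gives the scaling limit and its covariance (Theorem \ref{t.clt}). We deduce the exponent for closed histories (Theorem \ref{t.closed}). In the case relevant to the Potts model we also solve the equation that says the inventory has no drift (Theorem \ref{t.balance}).

Section \ref{s.maps} translates these results to maps. Theorem \ref{t.potts} gives, for every $q\in(0,4)$ and $w>0$, an explicit $v$ at which \eqref{e.kpz} holds up to a factor $n^{o(1)}$ and the infinite volume limit converges to LQG in the sense used in \cite{Sh}. For $q=2$ and $w=1$ it returns the known Ising point $1+v=(3+\sqrt5)/2$. Theorem \ref{t.bending} concerns the two-parameter model of Gwynne, Kassel, Miller and Wilson \cite{GKMW}. They found a scaling limit for part of the parameter range, with a covariance involving an undetermined constant, and they asked for the constant and for the remaining parameters. We answer both questions.

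The proofs are discrete, apart from standard Brownian estimates and one argument in complex analysis. An appendix discusses earlier work and the limits of what we prove.

\section{Inventories with feedback: setup and theorem statements}\label{s.setup}

\subsection{Defining the model}

Burgers have types $1$ and $2$ and are kept in a stack. A new burger goes on top. An order of type $j$ removes the highest burger of type $j$, if there is one. Fix numbers $a_{ij}>0$ and $b_{ij}\ge0$ with
\[
 a_{i1}+a_{i2}=b_{i1}+b_{i2}=\tfrac12\qquad(i=1,2).
\]
When the top burger has type $i$, the next step is a burger of type $j$ with probability $a_{ij}$, and an order of type $j$ with probability $b_{ij}$. We record step $t$ as $Y_t=e_j$ or $Y_t=-e_j$ respectively, where $e_1,e_2$ is the standard basis of $\R^2$. Let $Z_n=Y_1+\dots+Y_n$. Coordinates are written as superscripts, $|x|$ is the $\ell^1$ norm, and $c(x)=x^1+x^2$.

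As in \cite{Sh,GKMW}, we drive the process by i.i.d.\ symbols $X_t$, $t\in\Z$. A symbol is a burger or an order, labeled ``type 1'', ``type 2'', ``same as the top'' or ``opposite to the top''. The burger symbol ``type $j$'' has probability $\min_i a_{ij}$, and we call these two symbols \emph{free}. The remaining burger probability $|a_{11}-a_{21}|$ goes to ``same'' if $a_{11}>a_{21}$ and to ``opposite'' otherwise. The order symbols are defined from $b$ in the same way.

A \emph{run} is a process that starts from some stack, finite or infinite, and obeys the symbols. When its stack is empty, a run must obey free symbols, but it may respond to other symbols by any step, possibly using extra randomness.

\subsection{Defining the stationary word}

\begin{proposition}\label{p.stationary}
Almost surely there is exactly one sequence $(Y_t)_{t\in\Z}$ that obeys the symbols $(X_t)_{t\in\Z}$. It is stationary. Both $Y_t$ and the type $\tau_t$ of the top burger after step $t$ are functions of $(X_s)_{s\le t}$.
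\end{proposition}

\begin{proof}
Let $C$ be the simple random walk with $C_0=0$ that steps up at burger symbols and down at order symbols. For each $t$ there are infinitely many $s\le t$ such that $C_u>C_{s-1}$ for all $u\in[s,t]$. Given $C$, the corresponding symbols $X_s$ are free independently, with a fixed positive probability. So infinitely many of them are free. For such an $s$, the stack contains a burger made at time $s$ or later throughout $[s,t]$. Hence $Y_s,\dots,Y_t$ and $\tau_t$ are forced. Different choices of $s$ give consistent answers, because the fate of a burger depends only on later steps.
\end{proof}

Unless we mention a run, $Y$ and $Z$ refer to this stationary sequence. Set
\[
 \pi_i=\P(\tau_0=i),\qquad \lambda_j=\P(Y_0=e_j)=\pi_1a_{1j}+\pi_2a_{2j}.
\]
These numbers are positive, and $2\lambda_1+2\lambda_2=1$. The model is \emph{balanced} if $\E Y_0=0$.

\subsection{Random walks and closed words: main theorems}

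Define $\sigma_1,\sigma_2\ge0$ by
\begin{equation}\label{e.sigma}
 \sigma_1^2=2\lambda_1\frac{b_{21}}{a_{21}},\qquad \sigma_2^2=2\lambda_2\frac{b_{12}}{a_{12}} .
\end{equation}

\begin{theorem}\label{t.clt}
In a balanced model, $t\mapsto n^{-1/2}Z_{\lfloor nt\rfloor}$ converges in law, uniformly on compact sets, to a centered Brownian motion.
\begin{enumerate}
\item If $\sigma_1+\sigma_2>1$, its coordinates have variances $\sigma_1^2,\sigma_2^2$ and covariance $(1-\sigma_1^2-\sigma_2^2)/2$ at time one. The same limit holds for runs, uniformly in the initial stack.
\item If $\sigma_1+\sigma_2\le1$, it is a standard one-dimensional Brownian motion times a vector $\nu$ with $\nu^1,\nu^2\ge0$ and $c(\nu)=1$.
\end{enumerate}
\end{theorem}

When $\sigma_1+\sigma_2>1>|\sigma_1-\sigma_2|$ we call the model \emph{non-degenerate}. We then define $\kappa\in(4,\infty)$ by writing the correlation of the limit as
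\begin{equation}\label{e.kappa}
 -\cos\frac{4\pi}{\kappa}=\frac{1-\sigma_1^2-\sigma_2^2}{2\sigma_1\sigma_2}.
\end{equation}

A finite sequence of steps is a \emph{closed word} if its partial sums stay in $[0,\infty)^2$ and its total is $0$. Fix $\epsilon_j\ge\min_i a_{ij}$ with $\epsilon_1+\epsilon_2\le1$. Consider the run that starts empty and, whenever it is empty, makes a burger of type $j$ with probability $\epsilon_j$ and otherwise places an order. Let $W_n$ be the probability that its first $2n$ steps form a closed word.

\begin{theorem}\label{t.closed}
Suppose that the model is balanced and $b_{11},b_{22}>0$.
\begin{enumerate}
\item Condition the first $2n$ steps of this run to be closed, and recenter at a uniformly chosen time. As $n\to\infty$ the result converges in law to $(Y_t)_{t\in\Z}$ on every finite window.
\item If the model is non-degenerate, then $W_n=n^{-1-\kappa/4+o(1)}$.
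\end{enumerate}
\end{theorem}

A model that is symmetric in the two types is balanced. In general, balance is a condition on the unknown number $\pi_1$. We can make it explicit for the asymmetric version of Sheffield's model, in which
\begin{equation}\label{e.fkmodel}
 a_{ij}=a_j,\qquad b_{ij}=b_j+f\mathbf 1_{i=j},\qquad a_1+a_2=b_1+b_2+f=\tfrac12 .
\end{equation}
Here $f$ is the probability of an order for the freshest burger. We have $\sigma_j^2=2b_j$, so the right side of \eqref{e.kappa} is $f/(2\sqrt{b_1b_2})$. Suppose that $0<f<2\sqrt{b_1b_2}$, so that the model is non-degenerate. Define $0<\varphi<\theta<\pi/2$ by
\begin{equation}\label{e.angles}
 \cos\theta=\frac{f}{2\sqrt{b_1b_2}},\qquad \frac{\sin(\theta-\varphi)}{\sin\varphi}=\sqrt{b_1/b_2}.
\end{equation}

\begin{theorem}\label{t.balance}
For each such $(b_1,b_2,f)$, exactly one $a_1\in(0,\frac12)$ makes the model \eqref{e.fkmodel} balanced. It is given by
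\begin{equation}\label{e.balance}
 2a_1=2b_2+f+f\,\frac{\pi\tan\theta}{\theta}\cot\frac{\pi\varphi}{\theta}.
\end{equation}
\end{theorem}

\section{Inventories with feedback: constructions and proofs}\label{s.proofs}

Constants in this section may depend on the model, but not on $n$ or on an initial stack. Balance is not needed until Section \ref{ss.variance}.

\subsection{Cutting the past into pieces}

Suppose that the top burger at time $0$ was made at time $-T+1$. We call $Y_{-T+1},\dots,Y_0$ the first \emph{piece}, and its type is $\tau_0$. The next piece is defined in the same way from time $-T$, and so on. Let $T_0=T,T_1,\dots$ be the lengths of the pieces, and set
\[
 S_r=T_0+\dots+T_{r-1},\qquad B_n=Y_{-n+1}+\dots+Y_0 .
\]
Within a piece, the first burger is not consumed and all other burgers are. So the sum of the steps in a piece of type $1$ is $(1,-k)$, and in a piece of type $2$ it is $(-k,1)$, for some $k\ge0$. Write $\P_j,\E_j$ for conditioning on $\tau_0=j$, and let $\delta_j=\E_jB_T$.

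\begin{lemma}\label{l.pieces}
\begin{enumerate}
\item Under $\P_j$, the first piece is independent of the past before it, recentered at $-T$. That past has law $p_{j1}\P_1+p_{j2}\P_2$, where $p_{ji}=\pi_ia_{ij}/\lambda_j>0$.
\item Every burger in the stack at time $0$ begins a piece. If $S_r\le n<S_{r+1}$, then $B_n\le B_{S_r}$ in both coordinates.
\item The $\delta_j$ are finite, and $B_{S_r}/r$ tends almost surely to a constant vector $\delta$ with $c(\delta)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be a possible piece of type $j$ and length $s$. The top burger at each of its steps is determined by $\omega$, so its last $s-1$ steps have a well-defined product $P(\omega)$ of transition probabilities. The probability that the first piece is $\omega$, that $\tau_{-s}=i$, and that the recentered earlier past lies in a set $A$ is
\[
 \P(A,\ \tau_0=i)\,a_{ij}\,P(\omega).
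\]
This product form proves the first claim.

A burger in the stack at time $0$ was also present at the end of the piece in which it was made. At that moment the first burger of the piece was on top, so the two coincide. Also, in a proper terminal segment of a piece, every burger is consumed within the segment. This proves the second claim.

By the first claim, the types of the pieces form an irreducible Markov chain, and the pieces are independent given their types. Hence $B_{S_r}/r$ tends to an average $\delta$ of $\delta_1$ and $\delta_2$ with positive weights, whose coordinates lie in $[-\infty,1]$. Now $c(B_n)$ is a simple random walk, so it is unbounded above. By the second claim, so is $c(B_{S_r})$. Thus $c(\delta)\ge0$, and this forces the $\delta_j$ to be finite.
\end{proof}

We say that we are in \emph{Case I} if $c(\delta)=0$ and in \emph{Case II} if $c(\delta)>0$. This extends the dichotomy between $\chi=2$ and $\chi<2$ in \cite{Sh}.

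\begin{lemma}\label{l.tail}
We have $\E[T\wedge n]=O(\sqrt n)$ and $\E[|B_n|;T>n]=O(1)$. In Case I these quantities are $o(\sqrt n)$ and $o(1)$.
\end{lemma}

\begin{proof}
Let $H$ be the first $m$ with $c(B_m)=1$. On $\{T>n\}$ we have $H>n$ and $|B_n|=-c(B_n)$. By optional stopping, $\E[c(B_{n\wedge H})^2]=\E[n\wedge H]=O(\sqrt n)$. This gives the first bound. With Cauchy--Schwarz it also gives
\[
 \E[|B_n|;T>n]^2\le O(\sqrt n)\,\P(T>n)\le O(n^{-1/2})\,\E[T\wedge n].
\]
It remains to show that $\E[T\wedge n]=o(\sqrt n)$ in Case I. Let $R_n=\max\{r:S_r\le n\}$. By Lemma \ref{l.pieces},
\[
 \max_{m\le n}c(B_m)=\max_{r\le R_n}c(B_{S_r})=o(R_n)\quad\text{a.s.}
\]
The left side divided by $\sqrt n$ converges in law to a positive random variable. So $R_n/\sqrt n\to\infty$ in probability. Given the earlier pieces, $T_r\wedge n$ has mean at least $p\,\E[T\wedge n]$, where $p=\min p_{ji}$. Since $\sum_{r=0}^{R_n}(T_r\wedge n)\le2n$, we get $p\,\E[T\wedge n]\,\E[R_n]\le2n$, and the claim follows.
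\end{proof}

\subsection{Forgetting the initial stack}

\begin{lemma}\label{l.forget}
There are functions $U_n$ and $\tilde Z_0,\dots,\tilde Z_n$ of $X_1,\dots,X_n$ such that
\[
 \max_{m\le n}|Z_m-\tilde Z_m|\le U_n,
\]
both for the stationary word and for every run started at time $0$. For each integer $\ell\ge1$ we have $\|U_n\|_\ell=O(\E[T\wedge n])$.
\end{lemma}

\begin{proof}
Number the pieces from $0$. Let $J=S_{r+1}$, where $r$ is the first piece that begins with a free symbol. Suppose that $J\le n$, and consider any other process that obeys $X_{-n+1},\dots,X_0$. It makes the same burger at the free symbol, so it reproduces the whole of that piece. It then has the same top burger, so it reproduces the piece that follows in time, and so on. Thus the event $\{J\le n\}$ is determined by these $n$ symbols, and on this event they determine $\tau_0$, for every run.

Given $Y$, the burgers come from free symbols independently, each with probability at least $\beta=2\min a_{ij}$. Therefore
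\[
 \E[J\wedge n]\le\sum_{r\ge0}(1-\beta)^r\,\E[T_r\wedge n]=O(\E[T\wedge n]).
\]

Let $J_t$ be the analog of $J$ at time $t$. Call $t\ge1$ \emph{unsettled} if $J_{t-1}>t-1$. Let $U_n$ count the unsettled times up to $n$, and let $\tilde Z_m$ be the sum of the steps at the other times up to $m$. The first assertion follows.

If $t_1<\dots<t_\ell$ are unsettled and $t_0=1$, then $J_{t_i-1}>t_i-t_{i-1}$ for each $i$. These events depend on disjoint sets of symbols. Summing over the $t_i$ gives $\E\binom{U_n}{\ell}\le\E[J\wedge n]^\ell$, which proves the moment bound.
\end{proof}

\subsection{Variances and higher moments}\label{ss.variance}

\begin{lemma}\label{l.variance}
In a balanced model $\E|Z_n|^2=O(n)$. Every sequence of $n$ tending to infinity has a subsequence along which
\begin{equation}\label{e.var}
 n^{-1}\Var Z_n^j\to(1-s_j)\,2\lambda_j+s_j\sigma_j^2\qquad(j=1,2)
\end{equation}
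for some $s_1,s_2\in[0,1]$. The two numbers $\sigma_j^2-2\lambda_j$ have the same sign. In Case I we have $s_1=s_2=1$ and $p_{21}\delta_1+p_{12}\delta_2=0$.
\end{lemma}

\begin{proof}
Let $h_j(n)=\E_jB_n$ and $g_j(n)=\E_jB_{n\wedge T}$. By Lemmas \ref{l.pieces} and \ref{l.tail}, $g_j$ is bounded, and it tends to $\delta_j$ in Case I. Lemma \ref{l.pieces} gives the renewal equation
\begin{equation}\label{e.renewal}
 h_j(n)=g_j(n)+\sum_{s=1}^n\P_j(T=s)\sum_ip_{ji}h_i(n-s).
\end{equation}
Put $h=h_1-h_2$. Balance gives $\pi_1h_1+\pi_2h_2=0$, and so $\sum_ip_{ji}h_i=(p_{j1}-\pi_1)h$. Since $\pi_1=2\lambda_1p_{11}+2\lambda_2p_{21}$ lies between $p_{11}$ and $p_{21}$,
\[
 |p_{11}-\pi_1|+|p_{21}-\pi_1|=|p_{11}-p_{21}|<1 .
\]
Subtracting the two equations \eqref{e.renewal} therefore shows that $h$ is bounded.

Pass to a subsequence along which the Ces\`aro means of $h,g_1,g_2$ converge to $\bar h,\bar g_1,\bar g_2$. Convolution with a probability distribution changes the Ces\`aro means of a bounded sequence by $o(1)$. So \eqref{e.renewal} gives
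\begin{equation}\label{e.limit}
 p_{12}\bar h=\bar g_1,\qquad p_{21}\bar h=-\bar g_2 .
\end{equation}
Let $s_j$ be the $j$th coordinate of $\bar g_j$. Then $\bar h=(s_1/p_{12},\,-s_2/p_{21})$. We have $s_j\le1$, with equality in Case I. The other coordinate of each $\bar g_j$ is at most $0$, so \eqref{e.limit} gives $s_j\ge0$. In Case I it also gives $p_{21}\delta_1+p_{12}\delta_2=0$.

Given the past, $Y_1$ has mean $d_{\tau_0}$, where $d_i=(a_{i1}-b_{i1},\,a_{i2}-b_{i2})$ and $c(d_i)=0$. By balance, $\pi_1d_1=-\pi_2d_2=(\eta,-\eta)$, with
\[
 \eta=\pi_2(b_{21}-a_{21})=\pi_1(b_{12}-a_{12}).
\]
Thus $\E[Y_1^1B_m^1]=\eta h^1(m)$ and $\E[Y_1^2B_m^2]=-\eta h^2(m)$. Balance also gives $\E[(Y_1^j)^2]=2\lambda_j$. By stationarity,
\[
 \Var Z_n^1=2\lambda_1n+2\eta\sum_{m<n}h^1(m),\qquad
 \Var Z_n^2=2\lambda_2n-2\eta\sum_{m<n}h^2(m).
\]
Finally, $2\eta/p_{12}=\sigma_1^2-2\lambda_1$ and $2\eta/p_{21}=\sigma_2^2-2\lambda_2$. All the claims follow.
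\end{proof}

\begin{lemma}\label{l.moments}
In a balanced model $\|Z_n\|_\ell=O(\sqrt n)$ for every $\ell$, and the same bound holds uniformly over runs.
\end{lemma}

\begin{proof}
We use a classical doubling argument and induct on the integer $\ell\ge3$. By Lemmas \ref{l.tail} and \ref{l.forget}, $Z_{2n}$ differs by $O(\sqrt n)$ in $L^\ell$ from a sum of two independent copies of $\tilde Z_n$. Expand the $\ell$th power of the sum of their norms. By the induction hypothesis the mixed terms have mean $O(n^{\ell/2})$. Hence
\[
 \|Z_{2n}\|_\ell\le2^{1/\ell}\|Z_n\|_\ell+O(\sqrt n).
\]
Since $2^{1/\ell}<\sqrt2$, this proves the bound for powers of two. Binary expansion and stationarity give it for all $n$, and Lemma \ref{l.forget} transfers it to runs.
\end{proof}

\subsection{Proof of Theorem \ref{t.clt}}

By Lemma \ref{l.moments} and Kolmogorov's criterion, the rescaled walks are tight. Their subsequential limits are continuous and have stationary increments, and second moments pass to the limit.

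\medskip\noindent\textbf{Case I.} Here $U_n=o(\sqrt n)$ in probability. By Lemma \ref{l.forget}, every subsequential limit has independent increments, so it is a centered Brownian motion. Its variances are $\sigma_j^2$ by Lemma \ref{l.variance}. The sum of its coordinates has variance $1$, which determines the covariance and implies $\sigma_1+\sigma_2\ge1$. If equality holds, the limit has the form in part 2 of the theorem, with $\nu=(\sigma_1,\sigma_2)$. Lemma \ref{l.forget} also gives uniformity over runs.

\medskip\noindent\textbf{Case II.} Let $\nu=\delta/c(\delta)$. We claim that $Z_n-\nu C_n=o(\sqrt n)$ in probability. Cut the past into pieces starting from time $n$, and stop at the first piece whose initial burger was made at a time $t+1\le0$. Say this takes $R$ pieces. That burger is in the stack at time $0$. By Lemma \ref{l.pieces}, the interval $(t,0]$ therefore consists of a whole number $R'$ of the pieces seen from time $0$.

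The first $R-1$ pieces lie in $(0,n]$, so $C$ increases by at most $2\max_{0\le m\le n}|C_m|$ across them. Since $c(\delta)>0$, the law of large numbers in Lemma \ref{l.pieces} shows that $R/\sqrt n$ is tight. Next, $C_0-C_t\le R+|C_n|$, so $R'/\sqrt n$ is tight too. The same law of large numbers now shows that $Y_s-\nu c(Y_s)$ sums to $o(\sqrt n)$ in probability over each of $(t,n]$ and $(t,0]$. This proves the claim.

So the limit is $\nu$ times a standard Brownian motion. If $\nu^j<0$, then $\sup_nB_n^j<\infty$ almost surely by Lemma \ref{l.pieces}, which is incompatible with this limit. Hence $\nu^j\ge0$. By \eqref{e.var}, $(\nu^j)^2$ lies between $2\lambda_j$ and $\sigma_j^2$. If $\sigma_j^2\ge2\lambda_j$ for both $j$, then
\[
 1=\nu^1+\nu^2\ge\sqrt{2\lambda_1}+\sqrt{2\lambda_2}>1,
\]
which is impossible. So $\sigma_j^2<2\lambda_j$ for both $j$. Then $\sigma_j\le\nu^j$, and $\sigma_1+\sigma_2\le1$.

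\medskip
Thus $\sigma_1+\sigma_2>1$ forces Case I, and $\sigma_1+\sigma_2<1$ forces Case II. When $\sigma_1+\sigma_2=1$, either case gives part 2. \qed

\subsection{Proof of Theorem \ref{t.closed}}

Since $b_{11},b_{22}>0$, a stack of size $s$ can be emptied in exactly $m$ steps, with no unfilled order, whenever $m-s$ is even and non-negative. This has probability at least $e^{-O(m)}$.

\medskip\noindent\textbf{The local limit.} Let $m=\lceil n^{3/4}\rceil$. Make $m$ burgers of each type, and then let the run take $2n-6m$ steps. By Lemma \ref{l.moments} and a union bound, it stays within distance $m/2$ of $(m,m)$ with probability tending to one. The last $4m$ steps can then empty the stack. Hence $W_n\ge e^{-o(n)}$.

We now argue as in \cite[Section 4.2]{Sh}. The probability that the frequency of a fixed pattern in $X_1,\dots,X_{2n}$ deviates from its mean by a fixed amount is exponentially small. So the conditioned and recentered symbols converge in law to i.i.d.\ symbols. By the proof of Lemma \ref{l.forget}, the steps in a given window are a fixed function of the symbols in a larger window, except on a set of patterns of arbitrarily small probability. This proves part 1.

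\medskip\noindent\textbf{Brownian estimates.} Let $\mu=\kappa/8$, and let $q_t(x,y)=q_t(y,x)$ be the transition density of the limiting Brownian motion killed on leaving the quadrant. A linear map turns this process into standard Brownian motion in a wedge of angle $4\pi/\kappa=\pi/(2\mu)$. The standard heat kernel estimates for a wedge (see \cite{GSC}) give constants $A_0,a_0>0$ such that
\begin{equation}\label{e.heat}
 q_t(x,y)\le A_0\,t^{-1}\min\{1,(|x|/\sqrt t)^{2\mu}\}\,e^{-a_0|x-y|^2/t}.
\end{equation}
Fix a closed disc $D$ in the open quadrant. The same estimates show that $q_{K-1}(x,y)$ is at least a constant times $K^{-1-\mu}$ when $K\ge2$, $x\in D$ and $y\in\sqrt K D$.

\medskip\noindent\textbf{Upper bound.} Fix $\varepsilon>0$ and an integer $\ell>2+2\mu$. Let $V_m(x)=(1+|x|/\sqrt m)^\ell$. Start a run from any stack with $x^j$ burgers of type $j$, and let it take $(K-1)m$ steps. Let $x'$ be $x$ plus the sum of the steps, and let $Q$ be the event that every order is filled. We claim that, for a large fixed integer $K$ and all large $m$,
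\begin{equation}\label{e.lyapunov}
 \E[V_{Km}(x');Q]\le K^{-\mu+\varepsilon}V_m(x),\qquad
 \E\Big[\frac1{V_m(x')};Q\Big]\le\frac{K^{-1-\mu+\varepsilon}}{V_{Km}(x)} .
\end{equation}
For Brownian motion, integrating \eqref{e.heat} gives both inequalities with a constant independent of $K$ in place of $K^\varepsilon$. (For the second, exchange $x$ and $y$ in \eqref{e.heat}. When $|x|>\sqrt{Km}$, treat $|y|\le|x|/2$ and $|y|>|x|/2$ separately.) Theorem \ref{t.clt}, Lemma \ref{l.moments} and compactness transfer this to runs, uniformly over $|x|\le L\sqrt m$, for any fixed $L$.

For $|x|>L\sqrt m$, with $L=L(K)$ large, we drop $Q$ and use Lemma \ref{l.moments}. The first expectation is then at most a constant times $K^{-\ell/2}V_m(x)$. For the second, the moment of order $\ell+1$ gives $\P(|x'|<|x|/2)\le(|x|/\sqrt m)^{-\ell}$. So the expectation is at most a constant times $(|x|/\sqrt m)^{-\ell}$, and hence at most a constant times $K^{-\ell/2}/V_{Km}(x)$. These constants do not depend on $K$, and \eqref{e.lyapunov} follows.

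Let $m_r=m_0K^r$ with $m_0$ large, and choose $r$ with $3m_r\le2n<3m_{r+1}$. Iterating the first inequality shows that every order in the first $m_r$ steps is filled with probability $O(m_r^{-\mu+\varepsilon})$. Let $F_m(x)$ be the supremum, over stacks with counts $x$, of the probability of filling every order for $m$ steps and ending empty. Since $F_{m_0}$ has finite support, iterating the second inequality gives $F_{m_r}(x)=O(m_r^{-1-\mu+\varepsilon})/V_{m_r}(x)$. We apply this to the last $m_r$ steps and obtain $W_n=O(n^{-1-2\mu+2\varepsilon})$.

\medskip\noindent\textbf{Lower bound.} We require that every order be filled, and that the counts lie in $\sqrt{m_i}D$ at the times $m_i$ and $2n-m_i$ for $0\le i\le r$. We use Theorem \ref{t.clt} and the lower bound on $q_{K-1}$, with $K$ and then $m_0$ large. Each outward stage has conditional probability at least $K^{-\mu-\varepsilon}$, and each inward stage at least $K^{-1-\mu-\varepsilon}$. The middle stage, the first $m_0$ steps and the last $m_0$ steps each have conditional probability bounded below independently of $n$. So $W_n$ is at least a constant times $n^{-1-2\mu-2\varepsilon}$. \qed

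\subsection{Proof of Theorem \ref{t.balance}}

In the model \eqref{e.fkmodel} we have $\E Y_0^1=a_1-b_1-f\pi_1$. Every burger symbol is free, so $J=T$, and $\P(T>n)=O(n^{-1/2})$ uniformly in the parameters. Hence $\pi_1$ is a uniform limit of polynomials in the parameters, and it is continuous. The drift $\E Y_0^1$ is negative for $a_1$ near $0$ and positive for $a_1$ near $\frac12$. So some $a_1$ is balanced, and it suffices to show that every balanced $a_1$ satisfies \eqref{e.balance}.

\medskip\noindent\textbf{Two independent walks.} Read the symbols backward from time $0$ in blocks, as in \cite{BLR}. An order for the freshest burger forms one block together with the piece that precedes it. Any other symbol is a block by itself. Since $T$ is a stopping time for the backward sequence, the blocks are i.i.d.

Read the blocks at the times of a rate one Poisson process. Let $N_j$ be the number of orders minus the number of burgers of type $j$ read so far. Each block changes at most one of $N_1,N_2$, so these processes are independent. The process $N_1$ jumps by $-1$ at rate $a_1$ and by $+1$ at rate $b_1$. At rate $f\pi_2$ it jumps by the number $k$ attached to a piece of type $2$. The description of $N_2$ is symmetric.

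Since $\sigma_1+\sigma_2>1$ we are in Case I. Here $p_{ji}=\pi_i$, so Lemma \ref{l.variance} gives $\pi_2\E_2k=\pi_1$ and $\pi_1\E_1k=\pi_2$. Together with balance, this shows that both $N_j$ have mean zero. So the time $\xi_j$ at which $N_j$ first hits $-1$ is finite and has infinite mean. It also has a density. The first piece ends at time $\xi_1\wedge\xi_2$, and its number $k$ is the value of the other walk at that time.

Let $G_j(x)=\E[x^k;\tau_0=j]$. Set
\[
 x_1=1+u_1=\E e^{-s\xi_1}\quad(\Re s\ge0),\qquad x_2=1+u_2=\E e^{s\xi_2}\quad(\Re s\le0).
\]
Then $\Re u_j<0$ for $s\ne0$. Conditioning on the first jump of $N_1$ gives
\[
 (s+a_1+b_1+f\pi_2)\,x_1=a_1+b_1x_1^2+fx_1G_2(x_1),
\]
and there is a symmetric equation for $x_2$, with $-s$ in place of $s$. In particular, as $s\to\infty$ in the respective half-planes,
\begin{equation}\label{e.infinity}
 u_1=-1+a_1/s+O(s^{-2}),\qquad u_2=-1-a_2/s+O(s^{-2}).
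\end{equation}
For imaginary $s$, we compute $\E e^{-s(\xi_1-\xi_2)}$ by the Markov property at $\xi_1\wedge\xi_2$ and find
\[
 x_1x_2=x_2G_1(x_2)+x_1G_2(x_1).
\]
Now eliminate $G_1$ and $G_2$, using $a_j=b_j+f\pi_j$. The result is
\begin{equation}\label{e.conic}
 b_1u_1^2+b_2u_2^2+fu_1u_2=s(u_1-u_2),\qquad s\in i\R .
\end{equation}

\medskip\noindent\textbf{Analytic continuation.} Let $P=2b_1u_1+fu_2-s$ and $R=2b_2u_2+fu_1+s$. By \eqref{e.conic}, $R^2$ agrees on $i\R$ with
\[
 \Delta=s^2+(2f+4b_2)su_1-(4b_1b_2-f^2)u_1^2=(s+\alpha u_1)(s-\alpha'u_1),
\]
where $\alpha,\alpha'>0$ are constants. The function $\Delta$ is defined on $\Re s\ge0$. For $s\neq0$ its second factor has positive real part, and its first factor does not vanish on $i\R$.

The map $s\mapsto-\alpha u_1(s)$ is a bounded analytic map of the open right half-plane into itself. By the Schwarz lemma it has at most one fixed point, and its derivative there has modulus less than one. It does have a fixed point $s_+>0$, because its slope at $0$ is $\alpha\E\xi_1=\infty$. So $s_+$ is the only zero of $\Delta$ other than $0$. This zero is simple, and $\Delta<0$ on $(0,s_+)$.

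Hence $\Delta$ has a square root off $[0,s_+]$ that is asymptotic to $s$ at infinity. By continuity this root equals $R$ on $i\R$. By Morera's theorem, the formula $u_2=(\sqrt\Delta-fu_1-s)/(2b_2)$ continues $u_2$ to a bounded analytic function on $\mathbb C\setminus[0,s_+]$. In the same way $u_1$ continues to $\mathbb C\setminus[s_-,0]$ for some $s_-<0$. Equation \eqref{e.conic} persists, and \eqref{e.infinity} gives the expansions at infinity.

The functions $P$ and $R$ are real on $\R\setminus[s_-,s_+]$. The boundary values of $R$ are purely imaginary on $(0,s_+)$, and $R(s_+)=0$. The same holds for $P$ on $(s_-,0)$ and at $s_-$. At $s_+$ we have $2b_2P=(4b_1b_2-f^2)u_1-(2b_2+f)s<0$. Symmetrically, $R(s_-)<0$.

\medskip\noindent\textbf{Solving the equation.} Put $p=-\sqrt{2b_2}\,P/s$ and $r=\sqrt{2b_1}\,R/s$. Equation \eqref{e.conic} says that $b_2P^2+b_1R^2-fPR=s^2/2$, or equivalently $p^2+r^2+2pr\cos\theta=1$. The complement of $[s_-,s_+]$ in the Riemann sphere is simply connected. So it carries an analytic function $\zeta$ with $\sin\zeta=p\sin\theta$ and $\cos\zeta=r+p\cos\theta$. We then have
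\[
 \sin\zeta=p\sin\theta,\qquad\sin(\theta-\zeta)=r\sin\theta,
\]
and by \eqref{e.angles} we may take $\zeta(\infty)=\varphi$.

The function $\zeta$ is real on $\R\setminus[s_-,s_+]$. Since $r>0$ on $(s_+,\infty)$, while $r(s_+)=0$ and $p(s_+)>0$, we get $\zeta(s_+)=\theta$. On the upper side of $(0,s_+)$ the function $r$ is purely imaginary, so $\Re\zeta=\theta$ there. In the same way $\zeta(s_-)=0$, and $\Re\zeta=0$ on the upper side of $(s_-,0)$.

It follows that $\Phi=\cos(\pi\zeta/\theta)$ has real boundary values on $\R\setminus\{0\}$. By reflection it is analytic on the sphere minus $0$. Since $|e^{\pm i\zeta}|=O(1/|s|)$ near $0$, the non-constant function $\Phi$ is a polynomial in $1/s$, of some degree $d\ge1$. Near $0$ in the upper half-plane, one of $e^{\pm i\pi\zeta/\theta}$ is asymptotic to $2\Phi$. So $\Re\zeta$ changes by $\pm d\theta+o(1)$ along a small semicircle around $0$. We have seen that it changes by $\pm\theta$. Hence $d=1$.

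Write $\zeta=\varphi+\zeta_1/s+\zeta_2/s^2+\cdots$. The coefficient of $s^{-2}$ in $\Phi$ vanishes, so
\begin{equation}\label{e.zeta2}
 \zeta_2=-\frac{\pi}{2\theta}\,\zeta_1^2\cot\frac{\pi\varphi}{\theta}.
\end{equation}
On the other hand, \eqref{e.infinity} gives
\[
 \frac{\sin\zeta}{\sin\varphi}=-\frac Ps=1+\frac{2b_1+f}{s}+\frac{fa_2-2a_1b_1}{s^2}+\cdots,
\]
and \eqref{e.angles} gives $\cot\varphi=(2b_1+f)/(f\tan\theta)$. Comparing coefficients, we get $\zeta_1=f\tan\theta$, so that $\zeta_1^2=4b_1b_2-f^2$, and
\[
 \zeta_2\cot\varphi=\tfrac12\zeta_1^2+fa_2-2a_1b_1=(2b_1+f)(b_2+\tfrac f2-a_1).
\]
Thus $\zeta_2=\zeta_1(b_2+f/2-a_1)$. With \eqref{e.zeta2}, this is \eqref{e.balance}. \qed

\section{Random planar maps}\label{s.maps}

\subsection{Encoding}

We use two known bijections, in the form given in \cite[Section 4.1]{Sh}. The first is due to Mullin \cite{Mu}. It identifies closed words of length $2n$ with rooted planar maps that have $n$ edges and a distinguished spanning tree. Burgers of type $1$ correspond to tree edges, so there are $|V(M)|-1$ of them. The two coordinates of the walk are the contour functions of the tree and of its dual tree.

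Call an order \emph{active} if it takes the top burger. The second bijection is due to Bernardi \cite{Be} and Sheffield \cite{Sh}. It identifies pairs $(M,A)$, where $A\subset E(M)$ is arbitrary, with closed words for $M$ in which some of the active orders are marked. If $m_j$ orders of type $j$ are marked, then $|A|=|V(M)|-1-m_1+m_2$, and $1+m_1+m_2$ loops separate $A$ from its dual. By Euler's formula, $k(A)=1+m_1$. Summing over the marks gives
\begin{equation}\label{e.tutte}
 P_M(q,v)=q\,v^{|V(M)|-1}\sum(1+q/v)^{I_1}(1+v)^{I_2}.
\end{equation}
Here the sum is over closed words for $M$, and $I_j$ counts the active orders of type $j$.

Suppose that a sequence of random decorated maps has words that converge locally, as in Theorem \ref{t.closed}. Suppose also that the limiting walk scales to a Brownian motion with correlation $-\cos(4\pi/\kappa)$. We then say that the maps have \emph{peanosphere limit $\kappa$}. By \cite{DMS,GHMS}, this Brownian motion (after each coordinate is rescaled) encodes an LQG cone with parameter $\gamma=4/\sqrt\kappa$ decorated by a space-filling $\mathrm{SLE}_\kappa$.

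\subsection{The critical Potts model}

Fix $q=4\cos^2\theta$ with $0<\theta<\pi/2$. For $v>0$, define $\varphi\in(0,\theta)$ by $v=\sqrt q\,\sin(\theta-\varphi)/\sin\varphi$, and set
\[
 \rho(v)=\frac{q}{2(q+qv+v^2)}\Big(2+v+v\,\frac{\pi\tan\theta}{\theta}\cot\frac{\pi\varphi}{\theta}\Big).
\]

\begin{theorem}\label{t.potts}
For every $w>0$ there is a unique $v=v_c(q,w)>0$ such that
\begin{equation}\label{e.curve}
 \rho(v)=\frac{qw}{qw+v}.
\end{equation}
Let $\kappa=4\pi/(\pi-\theta)$. At $v=v_c(q,w)$,
\[
 \sum_{M:\,|E(M)|=n}w^{|V(M)|}P_M(q,v)=t^{-n}\,n^{-1-\kappa/4+o(1)},
 \qquad t=\frac{q(1-\rho(v))}{4(q+qv+v^2)} .
\]
At the same point, the pairs $(M,A)$ sampled with weight $w^{|V(M)|}q^{k(A)}v^{|A|}$ have peanosphere limit $\kappa$.
\end{theorem}

\begin{proof}
Given $v>0$ and $\rho\in(0,1)$, consider the model \eqref{e.fkmodel} with
\[
 a_1=\frac\rho2,\qquad (b_1,b_2,f)=\frac{(v^2,\,q,\,qv)}{2(q+qv+v^2)},\qquad\epsilon_j=a_j .
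\]
The angles \eqref{e.angles} are the present $\theta$ and $\varphi$, and \eqref{e.kappa} gives the stated $\kappa$. By Theorem \ref{t.balance} we have $\rho(v)\in(0,1)$, and the model is balanced exactly when $\rho=\rho(v)$.

A closed word of length $2n$ for a map with $V$ vertices has probability
\[
 (a_1b_1)^{V-1}(a_2b_2)^{n-V+1}(1+q/v)^{I_1}(1+v)^{I_2}.
\]
If $\rho=qw/(qw+v)$, then $a_1b_1/(a_2b_2)=wv$. By \eqref{e.tutte}, the sum in the theorem is then $qw\,(a_2b_2)^{-n}W_n$, and the word of $(M,A)$ has the law of the run conditioned to be closed. When \eqref{e.curve} holds, the model is balanced and $a_2b_2=t$. So Theorems \ref{t.clt} and \ref{t.closed} give both conclusions.

It remains to show that \eqref{e.curve} has a unique solution. Its right side decreases strictly from $1$ to $0$, so it suffices to prove that $\rho(v)$ is non-decreasing. We use the monotonicity of stacks from \cite[Section 3.4]{Sh}. Start from an infinite alternating stack. At time $n$ its height is $m=C_n$. For $l\le m$, let $g(l)$ be $Z_n^1$ minus the number of type $1$ burgers above height $l$. A burger extends $g$ by $g(m+1)=g(m)+1$ or $g(m+1)=g(m)$. An order of type $1$, an order for the freshest burger and an order of type $2$ replace $g(l)$, for $l\le m-1$, by
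\[
 \min\{g(l),\,g(m)-1\},\qquad g(l),\qquad\max\{g(l),\,g(m)-(m-1-l)\}
\]
respectively. Each operation is monotone in $g$, and the three results are in increasing order.

As $v$ increases, $b_1$ increases and $b_2$ decreases. So for fixed $\rho$ we can couple the symbols in such a way that $Z_n^1$ is non-increasing in $v$. By Lemma \ref{l.forget}, the drift $\E Y_0^1$ is non-increasing in $v$. For each $v$ the drift is negative for $\rho<\rho(v)$ and positive for $\rho>\rho(v)$. Hence $\rho(v)$ is non-decreasing.
\end{proof}

\begin{remark}
At $v=\sqrt q$ we have $\varphi=\theta/2$, $\rho=1/2$ and $w=q^{-1/2}$, which is Sheffield's model. For a check away from self-duality, take $q=2$ and $v=(1+\sqrt5)/2$. Then $\cot\varphi=1+v$ and $\cot4\varphi=1/(4\sqrt5)$. We get $w=1$, $t=(3\sqrt5-5)/60$ and the exponent $7/3$. These are the values found for the Ising model on planar maps by Bernardi and Bousquet-M\'elou \cite{BBM1}, by a different method.
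\end{remark}

\subsection{Active spanning trees with bending energy}

For a map $M$ with a spanning tree $\mathcal T$, let $a(\mathcal T)$ be the number of active orders in its word. Let $d(\mathcal T)$ be the number of burgers that are placed directly on a burger of the same type. The model of \cite{GKMW} gives the pair $(M,\mathcal T)$ the weight $y^{a(\mathcal T)}z^{d(\mathcal T)}$.

\begin{theorem}\label{t.bending}
Let $y,z>0$. If $y<2z+1$, the model has peanosphere limit $\kappa$, where
\[
 \cos\frac{4\pi}{\kappa}=\frac{z-y}{1+z}.
\]
Each coordinate of the limit has variance $(1+z)/(2+2y)$ at time one, and
\[
 \sum_{(M,\mathcal T):\,|E(M)|=n}y^{a(\mathcal T)}z^{d(\mathcal T)}=\big(4(1+y)(1+z)\big)^n\,n^{-1-\kappa/4+o(1)}.
\]
If $y\ge2z+1$, the words still converge locally, and both coordinates of the limiting walk scale to the same Brownian motion, of variance $1/4$ at time one.
\end{theorem}

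\begin{proof}
For $i\ne j$, take
\[
 a_{ii}=\frac z{2+2z},\quad a_{ij}=\epsilon_j=\frac1{2+2z},\quad b_{ii}=\frac y{2+2y},\quad b_{ij}=\frac1{2+2y}.
\]
A closed word of length $2n$ has probability $(4(1+y)(1+z))^{-n}y^{a(\mathcal T)}z^{d(\mathcal T)}$. By symmetry the model is balanced and $\lambda_j=1/4$. So $\sigma_j^2=(1+z)/(2+2y)$, and $\sigma_1+\sigma_2>1$ exactly when $y<2z+1$. The right side of \eqref{e.kappa} is $(y-z)/(1+z)$. Now apply Theorems \ref{t.clt} and \ref{t.closed}. In the degenerate case, symmetry gives $\nu=(\frac12,\frac12)$.
\end{proof}

Every $\kappa\in(4,\infty)$ occurs. The stationary word is also defined for $y=0$, and Theorem \ref{t.clt} gives the same covariance formula there.

\appendix
\section{Background: earlier work and remaining questions}

The exponent in \eqref{e.kpz} is the one predicted by Knizhnik, Polyakov and Zamolodchikov \cite{KPZ}. It corresponds to the string susceptibility $1-\kappa/4$. Matrix model derivations for the Potts model include \cite{Daul,EB}. The closest work to Theorem \ref{t.potts} is that of Borot, Bouttier and Guitter \cite{BBG}. They rewrote the Potts model on general planar maps as a loop model and derived its critical variety analytically, at the level of rigor of mathematical physics. They also observed that the critical point is in general not self-dual. Our contribution is the proof of criticality, and we do not claim the first prediction of the curve. Trigonometric parametrizations like the one in the proof of Theorem \ref{t.balance} are familiar from that literature.

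Bernardi and Bousquet-M\'elou proved that the Potts generating function is algebraic for special values of $q$ \cite{BBM1} and that it satisfies a differential equation for all $q$ \cite{BBM2}. The critical behavior has been extracted from such equations for particular $q$, such as $q=2$. To our knowledge this has not been done for general $q$.

Much more is known at the self-dual point. Sheffield \cite{Sh} proved the scaling limit and Gwynne and Sun \cite{GS} proved the exponent. Cone exponents were deduced from the invariance principle in \cite{BLR,GMS}, and our proof of Theorem \ref{t.closed} develops that idea. The link between the burger model and the exact solution of the loop model is studied in \cite{BDS,DHPW}. Recent preprints treat critical Fortuin--Kasteleyn maps in stronger topologies; see for example \cite{OA}.

The eight symbols of Section \ref{s.setup} come from \cite{GKMW}, where a scaling limit is proved for $y\le1\le z$. The covariance there involves an expectation $\chi$ that is evaluated only in special cases, such as $z=1$. The plan of computing the variance by looking back to the origin of the top burger, and the dichotomy that results, are from \cite{Sh}. What we add is the renewal sequence of pieces, which evaluates the constant and removes the need for symmetry, and the solution of the balance equation.

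Three matters remain open here. Our asymptotics have an error $n^{o(1)}$. Our scaling limits concern the contour functions in infinite volume, and say nothing directly about distances or conformal structure. Finally, we do not analyze the Potts model for $v\ne v_c(q,w)$.

\end{document}
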